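\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\sd}{\mathsf d}
\newcommand{\DD}{\mathbf D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}

\title[Yau's integral bound below the exponent one]
{Yau's Scalar-Curvature Integral Bound\\
Holds for Every Exponent Below One}
\author{Claude}
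\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every complete $n$-manifold with $\Ric\geq-(n-1)$ is shown to satisfy
\[
 \int_{B(x,1)}|\Ric|^p\,dV\leq C(n,p)\,\bigl(\Vol B(x,1)\bigr)^{1-p},
 \qquad 0<p<1,
\]
with no noncollapsing assumption. The range of $p$ and the power of the
volume are optimal: the case $p=1$ is the local form of Yau's conjecture,
which was recently disproved. The estimate contains Gromov's volume-growth
conjecture. The proof combines a maximum principle for sums of dipole
fields with a packing estimate for nonsplitting balls.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Cohn-Vossen, a complete noncompact surface of nonnegative
curvature has total curvature at most $2\pi$ \cite{CohnVossen}. Yau asked
for a counterpart on complete $n$-manifolds with $\Ric\geq0$
\cite[Problem~9]{Yau}. For scalar curvature, his question is whether
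\begin{equation}\label{eq:yau}
 \limsup_{R\to\infty}R^{2-n}\int_{B(x,R)}\Scal\,dV<\infty.
\end{equation}
Naber formulated the local version \cite[Conjecture~3.5]{Naber},
\begin{equation}\label{eq:local-yau}
 \Ric\geq-(n-1)\quad\Longrightarrow\quad
 \int_{B(x,1)}\Scal\,dV\leq C(n).
\end{equation}
Hao and Zhu \cite{HaoZhu} and, independently, Xu \cite{Xu} constructed
collapsing counterexamples to both statements in dimension three. Products
give counterexamples for all $n\geq3$; see also \cite{Cheng}. This leaves
the problem of determining how much integrability of curvature a lower
Ricci bound does imply by itself.

Most positive results need a further hypothesis. Petrunin proved
\eqref{eq:local-yau} under a lower sectional-curvature bound
\cite{Petrunin}. When $\Vol B(x,1)\geq v>0$, Jiang and Naber bounded
$\int_{B(x,1)}|\Ric|^p$ by $C(n,p,v)$ for $p<1$; see
\cite[Theorem~2.17]{Naber} and the proof in \cite{CucinottaMondino}. Under
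the same volume assumption, Jiang and Liu reached $p=1$ on K\"ahler
manifolds \cite{JiangLiu}. Without a volume assumption, Smith proved
\[
 \int_{B(x,1)}|\Ric|^p\,dV\leq C(n,p)\bigl(\Vol B(x,1)\bigr)^{1-2p}
\]
in the range $p<1/2$ \cite{Smith}. One would-be consequence of
\eqref{eq:local-yau} is Gromov's conjecture that $\Ric\geq0$ and
$\Scal\geq1$ force $\Vol B(x,R)\leq C(n)R^{n-2}$ \cite{Gromov}. It was
recently proved by Ge, Kong--Zhu and Antonelli
\cite{Ge,KongZhu,Antonelli}, and extended in \cite{Koirala,Qin}.

Manifolds are connected, without boundary, and of dimension $n\geq2$.
Balls are open, and $\fint$ denotes an average. The following theorem shows
that \eqref{eq:yau} and \eqref{eq:local-yau} become true once the mean of
the curvature is replaced by its $L^p$-mean, for any $p<1$.

\begin{theorem}\label{thm:main}
Let $0<p<1$. If $(M^n,g)$ is complete and $\Ric\geq-(n-1)$, then, for
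every $x\in M$,
\begin{equation}\label{eq:main}
 \int_{B(x,1)}|\Ric|^p\,dV\leq C(n,p)\,\bigl(\Vol B(x,1)\bigr)^{1-p}.
\end{equation}
In particular, if $\Ric\geq0$, then, for every $x\in M$ and $R>0$,
\begin{equation}\label{eq:main-scaled}
 \Vol B(x,R)\left(\fint_{B(x,R)}\Scal^p\,dV\right)^{1/p}
 \leq C(n,p)\,R^{n-2}.
\end{equation}
\end{theorem}

\begin{remark}
For $n\geq3$ both estimates fail at $p=1$, by \cite{HaoZhu,Xu}. The
products $\R^{n-2}\times\mathbb S^2(\delta)$ with $\delta\to0$ show that
the exponent $1-p$ cannot be increased. If $\Ric\geq0$ and $\Scal\geq1$ on
a subset occupying a fraction $\theta$ of the volume of $B(x,R)$, then
\eqref{eq:main-scaled} gives
\[
 \Vol B(x,R)\leq C(n,p)\,\theta^{-1/p}R^{n-2}.
\]
The case $\theta=1$ is Gromov's conjecture. Its earlier proofs are not
used here.
\end{remark}

Theorem~\ref{thm:main} is the last member of a family. Let
$\rho_1\leq\dots\leq\rho_n$ be the Ricci eigenvalues. For
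$1\leq k\leq n-1$, let $\mathcal C_k(x)$ be the minimum, over orthonormal
bases of $T_xM$, of the intermediate curvature
$\sum_{a=1}^k\sum_{b=a+1}^n\sec(e_a,e_b)$ of \cite{BHJ}. Thus
$\mathcal C_{n-1}=\Scal/2$.

\begin{theorem}\label{thm:family}
Let $0<p<1$ and $1\leq k\leq n-1$, and let $(M^n,g)$ be complete with
$\Ric\geq-(n-1)$. Either let $F=(\rho_k)_+$, or assume
$\mathcal C_k\geq-n^2$ and let $F=(\mathcal C_k)_+$. Then
\[
 \left(\fint_{B(x,1)}F^p\,dV\right)^{1/p}
 \leq C(n,p)\,\bigl(\Vol B(x,1)\bigr)^{-2/(n-k+1)}.
\]
\end{theorem}

The power of the volume is attained by
$\R^{k-1}\times\mathbb S^{n-k+1}(\delta)$. For the least eigenvalue, the
method also reaches the exponent one. This gives an inequality of
Cohn-Vossen type with no hypothesis beyond $\Ric\geq0$.

\begin{proposition}\label{prop:endpoint}
If $(M^n,g)$ is complete, $n\geq3$, and $\Ric\geq0$, then
\[
 \int_{B(x,R)}\rho_1\,dV\leq C(n)R^{n-2}\qquad(x\in M,\ R>0).
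\]
\end{proposition}

Naber also conjectured \eqref{eq:local-yau} with a constant depending on a
lower volume bound \cite[Conjecture~2.18]{Naber}. That statement is not
addressed here. The constants $C(n,p)$ come from compactness arguments and
are not effective.

Curvature is controlled on most of any ball that almost splits off
$\R^{n-1}$, so the task is to count the other balls. In the noncollapsed
case the standard tool is quantitative stratification \cite{CNstrat}, which
relies on balls being almost conical at all but boundedly many scales. That
property is lost under collapse. We replace it by the following argument.
Pair off a family of small balls that do not almost split a line, place
opposite charges on each pair, and let $\phi_a$ be the resulting
potentials. For suitable $q<1$, the sum $\sum_a|\nabla\phi_a|^q$ is
subharmonic away from the charges. On each nonsplitting ball it loses a
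definite fraction of its supremum. It is therefore bounded independently of
the number of pairs, and this bounds their number.

The subharmonicity of $|\nabla\phi|^q$ for $q\geq(n-2)/(n-1)$ goes back to
Stein and Weiss \cite{SteinWeiss}. It is used under Ricci bounds in
\cite{ColdingMinicozzi,CNcodim}, and we need the nonsmooth version of Gigli
and Violo \cite{GigliViolo}. The decay of harmonic gradients at singular
points was studied in \cite{DPNZ}. The superposition argument appears to be
new. Our use of splitting maps and stopping times follows
\cite{CheegerColding,CJN,BPS}. The last step, from splitting to curvature,
is an integral form of an obstruction that also enters the work on Gromov's
conjecture; compare \cite[Corollary~3.2]{Antonelli}.

Section~2 carries out the dipole count and proves
Proposition~\ref{prop:endpoint}. Section~3 estimates the balls at which a
long run of splitting scales ends. Section~4 combines these estimates by
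induction on the number of split directions and proves
Theorems~\ref{thm:main} and~\ref{thm:family}. The induction passes through
factors of limit spaces, so we work with $\RCD$ spaces.
Appendix~\ref{app:tools} states the facts \ref{T:basic}--\ref{T:limit}
about them that are used.

\section{A dipole count of nonsplitting balls}

For the rest of the paper fix $n\geq2$, $0<p<1$, and an integer
$0\leq\ell\leq n-2$. In the application $\ell=k-1$. Put
\[
 \alpha=\frac{2p}{n-\ell}\in(0,1).
\]
Constants $c,C$ depend only on $n$, $p$ and any displayed parameters.
Suprema of measurable functions are essential suprema. Measures have full
support, and a point is allowed as an $\RCD$ space.

Let $\mathfrak X$ be the set of pointed $\RCD(-(n-1),n)$ spaces
$(X,\sd,\m,x)$ with $\m(B(x,1))=1$. It is compact and metrizable in the
pointed measured Gromov--Hausdorff topology \cite{GMS}. Fix a metric $\DD$
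for this topology, and write
\[
 X_{x,r}=\bigl(X,\ \sd/r,\ \m/\m(B(x,r)),\ x\bigr).
\]
For $0\leq j\leq n-1$, let $\mathfrak S_j\subset\mathfrak X$ be the closed
set of products $\R^j\times Y$ in which $Y$ is an $\RCD(0,n-j)$ space.

In this section $0\leq j\leq\ell$, $N=n-j\geq2$, and $(Y,\sd,\m)$ is an
$\RCD(0,N)$ space. A ball $B(y,r)\subset Y$ is
\emph{$\varepsilon$-nonsplitting} if
\[
 \DD\bigl((\R^j\times Y)_{(0,y),r},\mathfrak S_{j+1}\bigr)\geq\varepsilon.
\]

\begin{proposition}\label{prop:count}
There is $\beta=\beta(n,p)\in(0,1-p)$ with the following property. Let
$\varepsilon,\delta>0$, $0<\lambda\leq1$, and $\m(B(y_0,1))=1$. If
$j=\ell$, assume $\diam Y\geq\delta$. Let $P\subset B(y_0,3)$ be a
$\lambda$-separated set such that $B(y,\lambda)$ is
$\varepsilon$-nonsplitting for every $y\in P$. Then
\[
 \sum_{y\in P}\lambda^{(\ell-j)\alpha}\,\m(B(y,\lambda))^{1-\alpha}
 \leq C(\varepsilon,\delta)\,\lambda^\beta.
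\]
\end{proposition}

We use the exponent $q=1-p/(N-1)$. Since $p<1$ and
$n-\ell\leq N\leq2(N-1)$, it satisfies
\begin{equation}\label{eq:q}
 q>\frac{N-2}{N-1},\qquad q\geq1-\alpha,\qquad
 (N-2p)-(N-1)q=1-p.
\end{equation}

\begin{lemma}\label{lem:loss}
For every $\varepsilon>0$ there are $K>2$ and $\eta\in(0,1)$ such that the
following holds. If $B(y,1)$ is $\varepsilon$-nonsplitting and
$\Psi=\sum_a|\nabla\phi_a|^q$, where the $\phi_a$ are any finite number of
harmonic functions on $B(y,K)$, then
\[
 \sup_{B(y,2)}\Psi\leq(1-\eta)\sup_{B(y,K)}\Psi.
\]
\end{lemma}

\begin{proof}
Otherwise, for each large $i$ there is a counterexample with $K=i^2$ and
$\eta=e^{-i}$. We suppress the index $i$ and normalize so that
\[
 \m(B(y,1))=1,\qquad \sup_{B(y,i^2)}\Psi=1,\qquad
 \sup_{B(y,2)}\Psi>1-e^{-i}.
\]
By \ref{T:kato}, the function $1-\Psi\in[0,1]$ is superharmonic. The weak
Harnack and Bishop--Gromov inequalities give
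\begin{equation}\label{eq:Psi-one}
 \int_{B(y,2i)}(1-\Psi)\,d\m\leq Ci^Ne^{-ci}\longrightarrow0.
\end{equation}
Put $f_a=|\nabla\phi_a|^{q/2}$, and let $\chi$ be a cutoff for
$B(y,i)\subset B(y,2i)$ as in \ref{T:gradient}. By \ref{T:kato} and
\eqref{eq:Psi-one},
\[
 \sum_a\int_{B(y,i)}|\nabla f_a|^2\,d\m
 \leq C\int(\Psi-1)\Delta\chi\,d\m\longrightarrow0,
 \qquad
 \sum_a\int_{B(y,1)}f_a^2\,d\m\longrightarrow1.
\]
Hence a multiple $\phi$ of one of the $\phi_a$ satisfies, with
$f=|\nabla\phi|^{q/2}$,
\[
 \int_{B(y,1)}f^2\,d\m=1,\qquad
 \int_{B(y,i)}|\nabla f|^2\,d\m\longrightarrow0.
\]
On every fixed ball, $\int|f-1|^2\,d\m\to0$ by the Poincar\'e inequality,
and $f$ is uniformly bounded by the mean value inequality for $f^2$. By
\ref{T:limit}, a subsequence of the spaces converges to an $\RCD(0,N)$
space carrying a harmonic function with gradient of length one. This limit
splits off a line, so its product with $\R^j$ lies in $\mathfrak S_{j+1}$.
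This contradicts the nonsplitting hypothesis.
\end{proof}

\begin{lemma}\label{lem:dipole}
Let $s\geq\lambda>0$ and $\mu>0$. Let $y_1,y_1',\dots,y_J,y_J'$ be $2J$
points of $B(o,s)$ at mutual distances at least $\lambda$, with
$\sd(y_a,y_a')\geq s/10$. Suppose that the ball of radius $\lambda$ about
each of them is $\varepsilon$-nonsplitting and has measure at least $\mu$.
Then
\[
 J\leq C(\varepsilon)\left(\frac{\lambda\,\m(B(o,s))}{s\,\mu}\right)^q.
\]
\end{lemma}

\begin{proof}
Rescale so that $\lambda=1$. For $s\leq100$ the claim follows from
doubling, so assume $s>100$. We call the $2J$ points poles. Take $K,\eta$
from Lemma~\ref{lem:loss}.

\smallskip
\noindent\emph{Step 1. The dipoles.}
By the Poincar\'e inequality, the functions $f\in W^{1,2}_{\rm loc}(Y)$
with $|\nabla f|\in L^2(Y)$, taken modulo constants, form a Hilbert space,
and the right side below is a bounded functional on it. Thus there is
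$\phi_a$ in this space such that, for all such $f$,
\begin{equation}\label{eq:dipole}
 \int\langle\nabla\phi_a,\nabla f\rangle\,d\m
 =\mu\left(\fint_{B(y_a,1)}f\,d\m-\fint_{B(y_a',1)}f\,d\m\right).
\end{equation}
In particular $|\Delta\phi_a|\leq1$, so $\phi_a$ is locally Lipschitz, and
it is harmonic off the two closed unit balls.

Let $y\in\{y_a,y_a'\}$ and $B=B(y,2K+6)$. Subtract a constant so that $0$
is a median of $\phi_a$ on $B$. Testing \eqref{eq:dipole} with
$f=\min\{(\pm\phi_a)_+,t\}$ gives $\int|\nabla f|^2\,d\m\leq\mu t$. Since
$f$ vanishes on half of $B$ and $\mu\leq\m(B)$, the Sobolev--Poincar\'e
inequality in \ref{T:basic} yields
\[
 \frac{\m(B\cap\{|\phi_a|>t\})}{\m(B)}\leq C(K)\,t^{-\kappa},
 \qquad\kappa>1.
\]
Hence $\fint_B|\phi_a|\,d\m\leq C(K)$, and \ref{T:gradient} gives
\begin{equation}\label{eq:pole}
 |\nabla\phi_a|\leq C(K)\qquad\text{on }B(y_a,K+3)\cup B(y_a',K+3).
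\end{equation}
If $Y$ is noncompact, then $\m(B(z,\sd(o,z)/4))\to\infty$ as $z\to\infty$.
Since $|\nabla\phi_a|^2$ is integrable, and subharmonic outside a compact
set, the mean value inequality shows that it tends to zero at infinity.

\smallskip
\noindent\emph{Step 2. The maximum principle.}
Put $\Psi=\sum_a|\nabla\phi_a|^q$ and $A=\sup_Y\Psi<\infty$. Let $A'$ be
the supremum of $\Psi$ on the union of the balls of radius $2$ about the
poles. For $t>A'$, the function $(\Psi-t)_+$ vanishes on this union and has
compact support in the region where $\Psi$ is subharmonic. Using it as a
test function shows that it is zero. Thus $A=A'$.

Fix a pole $y$. At most $C(K)$ of the $\phi_a$ have a pole in
$\overline B(y,K+1)$, and \eqref{eq:pole} bounds their gradients on
$B(y,2)$. All the others are harmonic on $B(y,K)$, and
Lemma~\ref{lem:loss} applies to them. Therefore
$A\leq C(K)+(1-\eta)A$, that is,
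\begin{equation}\label{eq:Psi-bound}
 \Psi\leq C(\varepsilon).
\end{equation}

\smallskip
\noindent\emph{Step 3. The flux.}
Test \eqref{eq:dipole} with a $(50/s)$-Lipschitz function equal to one on
$B(y_a,s/50)$ and to zero outside $B(y_a,s/25)$. It follows that the
supremum of $|\nabla\phi_a|$ on the intervening annulus is at least
$cs\mu/\m(B(o,s))$. The function $\phi_a$ is harmonic on each ball of
radius $s/100$ centered in that annulus. The mean value inequality for
$|\nabla\phi_a|^q$ and doubling now give
\begin{equation}\label{eq:flux}
 \fint_{B(o,2s)}|\nabla\phi_a|^q\,d\m
 \geq c\left(\frac{s\mu}{\m(B(o,s))}\right)^q.
\end{equation}
Sum over $a$ and compare with \eqref{eq:Psi-bound}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Write
\[
 \gamma(y,r)=r^{(\ell-j)\alpha}\m(B(y,r))^{1-\alpha}
 =r^{N-2p}\left(\frac{\m(B(y,r))}{r^N}\right)^{1-\alpha}.
\]
There is $\beta=\beta(n,p)>0$, with $4\beta\leq1-p$, such that
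\begin{equation}\label{eq:gamma-small}
 \gamma(o,s)\leq C(\delta)s^{4\beta}
 \qquad(o\in B(y_0,3),\ 0<s\leq60).
\end{equation}
This is immediate if $j<\ell$. If $j=\ell$, it follows from reverse
doubling and $\diam Y\geq\delta$.

The measures $\m(B(y,\lambda))$, $y\in P$, lie between $c\lambda^N$ and
$C$. So $P$ is a union of at most $C\log(2/\lambda)$ classes on each of
which $\mu\leq\m(B(y,\lambda))<2\mu$ for some $\mu$. It suffices to bound
the sum over one class, still denoted by $P$, by
$C(\varepsilon,\delta)\lambda^{2\beta}$.

Choose $o\in P$ and $s\in\{\lambda,10\lambda,10^2\lambda,\dots\}$ to
maximize $s^{-2\beta}\#(P\cap B(o,s))$, and put $P'=P\cap B(o,s)$. Then
$s\leq60$ and $\#P\leq Cs^{-2\beta}\#P'$. If $s>\lambda$, every ball of
radius $s/10$ centered in $P$ contains at most $10^{-2\beta}\#P'$ points of
$P$. We can therefore remove from $P'$ pairs at distance at least $s/10$
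until at most $10^{-2\beta}\#P'$ points remain. Lemma~\ref{lem:dipole}
gives
\[
 \#P'\leq C(\varepsilon)\left(\frac s\lambda\right)^{(N-1)q}\vartheta^q,
 \qquad
 \vartheta:=\frac{\m(B(o,s))}{\mu}\left(\frac\lambda s\right)^N.
\]
This also holds if $s=\lambda$, since then $\#P'=1\leq\vartheta$.
Bishop--Gromov gives $\vartheta\leq2$. Each $y\in P$ satisfies
$\gamma(y,\lambda)\leq2(\lambda/s)^{N-2p}\vartheta^{\alpha-1}\gamma(o,s)$.
Consequently, by \eqref{eq:q} and \eqref{eq:gamma-small},
\[
 \sum_{y\in P}\gamma(y,\lambda)
 \leq C(\varepsilon)\,s^{-2\beta}\left(\frac\lambda s\right)^{1-p}
 \vartheta^{q+\alpha-1}\gamma(o,s)
 \leq C(\varepsilon,\delta)\lambda^{2\beta}.\qedhere
\]
\end{proof}

On a smooth manifold, the Ricci term in Bochner's formula can take the
place of Lemma~\ref{lem:loss}. This gives the endpoint estimate, which is
not needed later.

\begin{proof}[Proof of Proposition~\ref{prop:endpoint}]
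Rescale so that $R=1$. Let $\nu_0$ be the restriction of $\rho_1\,dV$ to
$B(x,1)$, and assume $\nu_0\neq0$. Choose $o\in M$ and
$s\in\{1,10^{-1},\dots\}$ to maximize $\nu_0(B(o,s))/s$. Let $\nu$ be the
restriction of $\nu_0$ to $B(o,s)$, and let $\Lambda$ be its mass. Then
$\nu_0(M)\leq\Lambda/s$, and the set $\Pi$ of pairs in $B(o,s)$ at distance
at least $s/10$ has $(\nu\otimes\nu)(\Pi)\geq\frac9{10}\Lambda^2$.

For $(y,y')\in\Pi$, solve $-\Delta\phi=\delta_y-\delta_{y'}$ by cutting off
local Green functions and correcting the error as in \eqref{eq:dipole}. The
solution depends continuously on the pair, and its energy outside
$B(o,2s)$ is bounded uniformly in the pair. Put $q_0=(n-2)/(n-1)$ and
$w_{y,y'}=|\nabla\phi|^{q_0}$. Away from the poles, Bochner's formula and
the refined Kato inequality give $\Delta w_{y,y'}\geq q_0\rho_1w_{y,y'}$
weakly. Near a pole, $w_{y,y'}$ is asymptotic to a dimensional multiple of
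the local Green function. Subtracting a larger multiple leaves a
subharmonic function that is bounded above, and hence extends across the
pole. Thus, on $M$,
\[
 \Delta w_{y,y'}\geq q_0\rho_1w_{y,y'}-C_n(\delta_y+\delta_{y'}).
\]
Since $\nu\leq\rho_1\,dV$, the function
$\Psi=\Lambda^{-1}\int_\Pi w_{y,y'}\,d\nu\,d\nu$ satisfies
$\Delta\Psi\geq\rho_1(q_0\Psi-2C_n)$. If $M$ is noncompact, it tends to
zero at infinity as in Step~1. So $h=(q_0\Psi-2C_n)_+$ has compact support,
and $\Delta h\geq q_0\rho_1h$ by Kato's inequality. Integration shows that
$h$ is harmonic, hence constant, and that $\rho_1h=0$. Therefore $h=0$ and
$\Psi\leq C(n)$.

The argument for \eqref{eq:flux}, with unit flux, gives
\[
 \fint_{B(o,2s)}w_{y,y'}\,dV
 \geq c\left(\frac{s}{\Vol B(o,s)}\right)^{q_0}\geq c\,s^{2-n}.
\]
Hence $\Lambda\leq C(n)s^{n-2}$ and $\nu_0(M)\leq C(n)s^{n-3}\leq C(n)$.
\end{proof}

\section{The split chains and thin chains}

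Let $(X,\sd,\m)$ be an $\RCD(-(n-1),n)$ space. By
\cite[Theorem~2.1]{KRS}, there are successively finer Borel partitions of
$X$ into \emph{cubes} of generations $i=0,1,\dots$, such that a cube $Q$ of
generation $i$ has a center $x_Q$ with
\[
 B(x_Q,r_Q/6)\subset Q\subset B(x_Q,2r_Q),\qquad r_Q=4^{-i}.
\]
Cubes of different generations are regarded as distinct, even when they
coincide as sets. Let $\cD_t(Q)$ be the set of descendants of $Q$ at
\emph{depth} $t$, that is, $t$ generations later. Put
$\cD(Q)=\bigcup_{t\geq0}\cD_t(Q)$ and $B_Q=B(x_Q,16r_Q)$. For
$Q'\in\cD_t(Q)$,
\begin{equation}\label{eq:cubes}
 B_{Q'}\subset B_Q,\qquad \m(B_Q)\leq C\m(Q),\qquad
 \m(Q)\leq C4^{nt}\m(Q').
\end{equation}
The balls $B_Q$ of any one generation have overlap at most $C$.

Write $X_Q=X_{x_Q,r_Q}$, regard $\R^\ell$ as an element of $\mathfrak X$,
and define
\[
 \begin{gathered}
 \sigma_j(Q)=r_Q+\DD(X_Q,\mathfrak S_j),\qquad
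 \tau(Q)=r_Q+\DD(X_Q,\R^\ell),\\
 \Gamma(Q)=r_Q^{\ell\alpha}\,\m(Q)^{1-\alpha},\qquad
 \Gamma(\cF)=\sum_{Q\in\cF}\Gamma(Q).
 \end{gathered}
\]
Thus $\sigma_j$ is small when $X$ almost splits off $\R^j$ at the scale of
$Q$. The quantity $\tau$ is small when $X$ is \emph{thin} at that scale,
meaning that it looks like $\R^\ell$ itself.

\begin{proposition}\label{prop:chains}
There is $\varepsilon_0\in(0,1)$ such that the following hold for every
$0<\varepsilon\leq\varepsilon_0$ and every cube $Q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $1\leq j\leq n-1$, $t\geq1$, and $\cF\subset\cD_t(Q)$. Suppose
that $\sigma_j\geq\varepsilon$ on $\cF$, and that $\sigma_j<\varepsilon$ on
all cubes strictly between $Q$ and a member of $\cF$. Then
\[
 \Gamma(\cF)\leq C(\varepsilon)\,4^{-(1-p)t}\,\Gamma(Q).
\]
\item Let $\cF\subset\cD(Q)$ be pairwise disjoint. Suppose that
$\tau<\varepsilon$ on $Q$ and on all cubes strictly between $Q$ and a
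member of $\cF$. Then $\Gamma(\cF)\leq C\,\Gamma(Q)$.
\end{enumerate}
\end{proposition}

Both parts are proved with harmonic maps. We include in their energy a
measurable weight $F\geq0$, which will be zero until the curvature estimate
in Section~4. For a harmonic map $u:B_Q\to\R^j$, set
\[
 G_u=\bigl(\langle\nabla u_a,\nabla u_b\rangle\bigr)_{a,b},\qquad
 E^F(u,Q)=r_Q^2\fint_{B_Q}\bigl(|\Hess u|^2+F\det G_u\bigr)\,d\m.
\]
Call $u$ \emph{normalized on $Q$} if $\fint_{B_Q}G_u\,d\m=I$. Let
$e_j^F(Q)$ be the smaller of $1$ and the infimum of $E^F(u,Q)$ over such
maps. Since $|\nabla G_u|\leq C|\nabla u||\Hess u|$, the Poincar\'e
inequality gives
\begin{equation}\label{eq:gram}
 \fint_{B_Q}\Bigl|G_u-\fint_{B_Q}G_u\Bigr|\,d\m
 \leq C\left(E^0(u,Q)\fint_{B_Q}|\nabla u|^2\,d\m\right)^{1/2}.
\end{equation}
If $u$ is normalized on $Q$, then \ref{T:basic} and \ref{T:gradient} give
$|\nabla u|\leq C$ on $B(x_Q,8r_Q)$.

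\begin{lemma}\label{lem:propagation}
Put $p'=(1+p)/2$. There is $\eta_0\in(0,1)$, independent of $F$, with the
following property. Let $\mathcal A_t(Q)$ consist of the cubes in
$\cD_t(Q)$ whose ancestors at depths $0,\dots,t-1$ all satisfy
$e_j^F<\eta_0$. Then
\[
 \sum_{Q'\in\mathcal A_t(Q)}\m(Q')\,e_j^F(Q')\leq C\,16^{-p't}\,\m(Q).
\]
\end{lemma}

\begin{proof}
Let $t_0\geq1$ be an integer to be chosen. Suppose that $u$ is normalized
on a cube $Q$ and that $E^F(u,Q)<\eta_0$. For $1\leq t\leq t_0$ and
$Q'\in\cD_t(Q)$, put $H=\fint_{B_{Q'}}G_u\,d\m$. By \eqref{eq:cubes} and
\eqref{eq:gram}, $|H-I|\leq C4^{nt_0}\eta_0^{1/2}$, which is at most $1/2$
if $\eta_0=\eta_0(t_0)$ is small. Then $H^{-1/2}u$ is normalized on $Q'$,
and its energy integrand is at most $2^n$ times that of $u$. Sum over $Q'$
using bounded overlap, and take the infimum over $u$. We obtain
\[
 \sum_{Q'\in\cD_t(Q)}\m(Q')e_j^F(Q')\leq C_0\,16^{-t}\m(Q)e_j^F(Q)
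\]
whenever $e_j^F(Q)<\eta_0$ and $t\leq t_0$. The constant $C_0$ does not
depend on $t_0$. Choose $t_0$ so that $C_016^{-t_0}\leq16^{-p't_0}$, and
iterate in steps of length $t_0$, with one shorter step at the end.
\end{proof}

\begin{lemma}\label{lem:thin}
There is $\varepsilon_1>0$ with the following property. Let
$\cF\subset\cD(Q_0)$ be pairwise disjoint. Suppose that
$\tau<\varepsilon_1$ on the set $\mathcal T$ consisting of the members of
$\cF$ and all their ancestors in $\cD(Q_0)$. Then
$\sum_{Q\in\cF}r_Q^\ell\leq Cr_{Q_0}^\ell$.
\end{lemma}

\begin{proof}
If $\ell=0$, smallness of $\tau(Q)$ forces $\diam X<r_Q/6$, so $Q=X$ and
$\cF$ has at most one member. Assume $\ell\geq1$. We may take $\cF$ finite
and nonempty, and argue by induction on its maximal depth.

We choose a small $\delta\in(0,1)$ first and $\varepsilon_1$ afterwards.
Since $\sigma_\ell\leq\tau$, Lemma~\ref{lem:compactness}(a) provides a
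harmonic map $u:B_{Q_0}\to\R^\ell$, normalized on $Q_0$, with
$E^0(u,Q_0)\leq\delta^2$. Let $\mathcal S$ be the set of maximal cubes
$Q\in\mathcal T$ such that
\[
 E^0(u,Q)>\delta\,2^{-t},\qquad t=\text{depth of }Q.
\]
The cube $Q_0$ is not in $\mathcal S$. By Lemma~\ref{lem:compactness}(c),
each $Q\in\mathcal T$ of depth $t$ satisfies
$\m(Q)\geq c\,4^{-(\ell+1)t}\m(Q_0)$. Bounded overlap gives
$\sum_{Q\in\cD_t(Q_0)}\m(Q)E^0(u,Q)\leq C16^{-t}\delta^2\m(Q_0)$. Hence,
for small $\delta$,
\begin{equation}\label{eq:stopped}
 \sum_{Q\in\mathcal S}\left(\frac{r_Q}{r_{Q_0}}\right)^\ell
 \leq\sum_{t\geq1}C\,4^t\cdot\frac{2^t}{\delta}\cdot16^{-t}\delta^2
 \leq C\delta\leq\frac12.
\end{equation}

Call $Q\in\mathcal T$ \emph{surviving} if neither it nor any of its
ancestors belongs to $\mathcal S$. Summing \eqref{eq:gram} along the
ancestors of a surviving cube $Q$ gives
$\fint_{B_Q}|G_u-I|\,d\m\leq C\delta^{1/2}$. Thus
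Lemma~\ref{lem:compactness}(d) applies to $u$ on every surviving cube.

Let $Q',Q''$ be distinct surviving members of $\cF$, and put
$D=\sd(x_{Q'},x_{Q''})$. Disjointness gives
$D\geq\max\{r_{Q'},r_{Q''}\}/6$, and $D\leq4r_{Q_0}$. Among $Q'$ and its
ancestors, let $Q$ be the one of least radius with $D\leq4r_Q$. Then
$D\geq r_Q/6$, and both centers lie in $B(x_Q,6r_Q)$. Therefore
\[
 |u(x_{Q'})-u(x_{Q''})|\geq D-r_Q/12\geq D/2.
\]
So the Euclidean balls $B(u(x_{Q'}),r_{Q'}/24)$ of the surviving members
are disjoint. They lie in a ball of radius $Cr_{Q_0}$, and hence these
members contribute at most $C_*r_{Q_0}^\ell$ to the sum. Apply the
inductive hypothesis, with constant $2C_*$, inside each cube of
$\mathcal S$. By \eqref{eq:stopped}, the total is at most
$2C_*r_{Q_0}^\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chains}]
By Lemma~\ref{lem:compactness}(a),(c), choose
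$\varepsilon_0\leq\varepsilon_1$ so that $\sigma_j<\varepsilon_0$ implies
$e_j^0<\eta_0$, and so that the children of a cube with
$\tau<\varepsilon_0$ have $\tau<\varepsilon_1$.

For (i), take $t_1,\eta_1$ from Lemma~\ref{lem:compactness}(b). If
$t>t_1$, the ancestor at depth $t-t_1$ of a member of $\cF$ has
$e_j^0\geq\eta_1$. It belongs to $\mathcal A_{t-t_1-1}(Q_1)$ for a child
$Q_1$ of $Q$. Lemma~\ref{lem:propagation} gives
\[
 \sum_{Q'\in\cF}\m(Q')\leq C(\varepsilon)\,16^{-p't}\m(Q),
\]
and this is trivial for $t\leq t_1$. By \eqref{eq:cubes} and
$(n-\ell)\alpha=2p$,
\[
 \frac{\Gamma(Q')}{\Gamma(Q)}
 =\frac{\m(Q')}{\m(Q)}\left(4^{-\ell t}\frac{\m(Q)}{\m(Q')}\right)^\alpha
 \leq C\,16^{pt}\,\frac{\m(Q')}{\m(Q)}.
\]
Since $16^{p-p'}=4^{-(1-p)}$, this proves (i). For (ii), H\"older's
inequality and Lemma~\ref{lem:thin} give
\[
 \Gamma(\cF)\leq\Bigl(\sum_{Q'\in\cF}r_{Q'}^\ell\Bigr)^\alpha
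 \Bigl(\sum_{Q'\in\cF}\m(Q')\Bigr)^{1-\alpha}\leq C\,\Gamma(Q).\qedhere
\]
\end{proof}

\section{The packing estimate and the curvature integral}

\begin{theorem}\label{thm:packing}
Let $X$ be an $\RCD(-(n-1),n)$ space and let $Q_0$ be a cube of generation
zero. For every $\varepsilon>0$,
\[
 \Gamma\bigl(\{Q\in\cD(Q_0):\sigma_{\ell+1}(Q)\geq\varepsilon,\
 \tau(Q)\geq\varepsilon\}\bigr)\leq C(\varepsilon)\,\m(Q_0)^{1-\alpha}.
\]
\end{theorem}

The sum runs over all generations at once. By
Lemma~\ref{lem:compactness}(c) and compactness, we may decrease
$\varepsilon_0$ so that the following hold.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S:types} If $Q$ and $Q'$ are equal, or one is a child of the
other, then $\sigma_{\ell+1}(Q)<\varepsilon_0$ and
$\tau(Q')<\varepsilon_0$ do not both hold.
\item\label{S:thick} Every $\R^\ell\times Y\in\mathfrak S_\ell$ with
$\diam Y\geq1$ is at distance greater than $\varepsilon_0$ from $\R^\ell$.
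\end{enumerate}
Given $0<\varepsilon\leq\varepsilon_0$ and $0\leq j\leq\ell$, call a cube
\emph{bad} if $\sigma_{j+1}\geq\varepsilon$ and, when $j=\ell$, also
$\tau\geq\varepsilon$. The next lemma transfers
Proposition~\ref{prop:count} to a block of finitely many generations.

\begin{lemma}\label{lem:block}
There are $C_1(\varepsilon)$ and $L_0(\varepsilon)\geq1$ such that, for
each integer $L\geq L_0$, some $\varepsilon'=\varepsilon'(\varepsilon,L)>0$
has the following property. If $Q$ is bad and $\sigma_j(Q)<\varepsilon'$,
then
\[
 \Gamma(\{Q'\in\cD_t(Q):Q'\text{ is bad}\})\leq C_14^{-\beta t}\,\Gamma(Q)
 \qquad(0\leq t\leq L).
\]
If $j=\ell$, then moreover $\tau\geq\varepsilon$ on $\cD_L(Q)$.
\end{lemma}

\begin{proof}
Fix $L$, and consider bad cubes $Q_i$ in varying spaces with
$\sigma_j(Q_i)\to0$. It suffices to verify the conclusions along a
subsequence. We may assume $X_{Q_i}\to\R^j\times Y$, with basepoint
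$(0,y_0)$, and we normalize $\m_Y(B(y_0,1))=1$.

If $j=\ell$, the limit has distance at least $\varepsilon$ from $\R^\ell$,
so $\diam Y\geq\delta(\varepsilon)>0$. Choose $L_0$ with
$4^{L_0}\delta\geq1$. The last assertion then follows from \ref{S:thick}.

Fix $t\leq L$ and put $\lambda=4^{-t}$. Along a subsequence, the centers of
the bad cubes in $\cD_t(Q_i)$ converge to a finite $(\lambda/6)$-separated
set of points $(z,y)$ within distance $2$ of the basepoint. Since
$r_{Q_i}\to0$, each corresponding ball $B(y,\lambda)\subset Y$ is
$\varepsilon$-nonsplitting. For a cube $Q_i'$ whose center tends to
$(z,y)$,
\[
 \limsup_i\frac{\Gamma(Q_i')}{\Gamma(Q_i)}
 \leq C\lambda^{\ell\alpha}\bigl(\lambda^j\m_Y(B(y,\lambda))\bigr)^{1-\alpha}.
\]
Let $P$ be a maximal $\lambda$-separated subset of the $y$-coordinates. At
most $C\lambda^{-j}$ of the points have $y$-coordinate within $\lambda$ of
a given point of $P$. By doubling, the sum of the right sides is therefore
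at most
\[
 C\sum_{y\in P}\lambda^{(\ell-j)\alpha}\m_Y(B(y,\lambda))^{1-\alpha}.
\]
Proposition~\ref{prop:count} bounds this by $C(\varepsilon)\lambda^\beta$,
with a constant independent of $L$. Take $C_1=2C(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
For $0\leq j\leq\ell$, consider the statement
\begin{equation}\label{eq:Pj}
 \Gamma(\{Q\in\cD(Q_0):\sigma_j(Q)\geq\varepsilon'\})
 \leq C(\varepsilon')\,\Gamma(Q_0)\qquad\text{for every }\varepsilon'>0.
\end{equation}
It holds for $j=0$. Indeed, $\sigma_0(Q)\to0$ uniformly as $r_Q\to0$ by
stability of the $\RCD$ condition, so only boundedly many cubes contribute.
Assume \eqref{eq:Pj} for some $j\leq\ell$, and fix
$\varepsilon\leq\varepsilon_0$. We show that the bad cubes in $\cD(Q_0)$
have total weight at most $C(\varepsilon)\Gamma(Q_0)$. This is
\eqref{eq:Pj} for $j+1$ if $j<\ell$, and it is the theorem if $j=\ell$.

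Consider a chain of consecutive cubes none of which is bad. If $j<\ell$,
they all have $\sigma_{j+1}<\varepsilon$. If $j=\ell$, then by
\ref{S:types} either they all have $\sigma_{j+1}<\varepsilon$ or they all
have $\tau<\varepsilon$. We call the chain split or thin accordingly.

Let $L\geq L_0$, and let $\mathcal N(Q)$ be the set of maximal bad cubes
among the descendants of $Q$ of depth at least $L$. Apply
Proposition~\ref{prop:chains} inside each cube of $\cD_L(Q)$ that is not
bad. This gives, for every $Q$,
\begin{equation}\label{eq:crude}
 \Gamma(\mathcal N(Q))\leq C(\varepsilon,L)\,\Gamma(Q).
\end{equation}

Now suppose that $Q$ is bad and $\sigma_j(Q)<\varepsilon'(\varepsilon,L)$.
If a member of $\mathcal N(Q)$ has depth $T>L$, its last bad proper
ancestor has some depth $0\leq t<L$. The chain between them contains a cube
of $\cD_L(Q)$, so it is split, by Lemma~\ref{lem:block}. Combining that
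lemma with Proposition~\ref{prop:chains}(i), and using $\beta<1-p$, we get
\[
 \frac{\Gamma(\mathcal N(Q))}{\Gamma(Q)}
 \leq C_14^{-\beta L}
 +\sum_{t<L}\sum_{T>L}C_14^{-\beta t}\,C(\varepsilon)4^{-\beta(T-t)}
 \leq C(\varepsilon)\,L\,4^{-\beta L}.
\]
Fix $L$ so that the right side is at most $1/2$. This also fixes
$\varepsilon'$.

Put $\mathcal G_0=\{Q_0\}$ and
$\mathcal G_{i+1}=\bigcup_{Q\in\mathcal G_i}\mathcal N(Q)$. No cube belongs
to two of these families, and their members are bad for $i\geq1$. Let
$\mathcal E$ consist of $Q_0$ and the cubes of $\cD(Q_0)$ with
$\sigma_j\geq\varepsilon'$. The preceding estimate and \eqref{eq:crude}
give
\[
 \Gamma(\mathcal G_{i+1})\leq\tfrac12\Gamma(\mathcal G_i)
 +C(\varepsilon)\,\Gamma(\mathcal G_i\cap\mathcal E).
\]
By \eqref{eq:Pj}, it follows that
$\sum_i\Gamma(\mathcal G_i)\leq C(\varepsilon)\Gamma(Q_0)$. Finally, every
bad cube in $\cD(Q_0)$ lies at depth less than $L$ in a member of some
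$\mathcal G_i$. The descendants of a cube $Q$ of depth less than $L$ have
total weight at most $C(L)\Gamma(Q)$. This completes the induction.
\end{proof}

We now let $X=M$ and $\m=\Vol$, with $M$, $k$ and $F$ as in
Theorem~\ref{thm:family}, and we take $\ell=k-1$.

\begin{lemma}\label{lem:curvature}
There is $\varepsilon_2>0$ such that $\sigma_k(Q)<\varepsilon_2$ implies
$e_k^F(Q)<\eta_0$. Moreover, for every cube $Q$,
\begin{equation}\label{eq:level}
 \m\bigl(Q\cap\{F>r_Q^{-2}\}\bigr)\leq C\,e_k^F(Q)\,\m(Q).
\end{equation}
\end{lemma}

\begin{proof}
Consider a sequence of cubes with $\sigma_k(Q)\to0$, and take the maps $u$
of Lemma~\ref{lem:compactness}(a). Put $\Ric^+=\Ric+(n-1)g\geq0$. Since
$r_Q\to0$, Bochner's formula integrated against a cutoff gives
\begin{equation}\label{eq:bochner}
 r_Q^2\fint_{B(x_Q,32r_Q)}
 \Bigl(|\Hess u|^2+\sum_a\Ric^+(\nabla u_a,\nabla u_a)\Bigr)dV
 \longrightarrow0.
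\end{equation}
Where $\det G_u>0$, let $V$ be the span of the gradients. As $|\nabla u|$
is bounded, $\det G_u$ is at most $C$ times the least eigenvalue of $G_u$.
Thus
\begin{equation}\label{eq:trace}
 (\tr_V\Ric^+)\det G_u\leq C\sum_a\Ric^+(\nabla u_a,\nabla u_a).
\end{equation}
By the min-max principle, $(\rho_k)_+\leq\tr_V\Ric^+$. Hence
$E^F(u,Q)\to0$ when $F=(\rho_k)_+$.

For $F=(\mathcal C_k)_+$, put $\Omega=du_1\wedge\dots\wedge du_k$, and let
$\mathcal W=dd^*+d^*d-\nabla^*\nabla$ be the Weitzenb\"ock curvature. In an
orthonormal basis whose first $k$ vectors span $V$,
\[
 \langle\mathcal W\Omega,\Omega\rangle
 =\det G_u\sum_{a\leq k<b}\sec(e_a,e_b).
\]
Twice the intermediate curvature of this basis equals
$\tr_V\Ric+\sum_{a\leq k<b}\sec(e_a,e_b)$. Since
$F\leq\mathcal C_k+n^2$, we obtain
\begin{equation}\label{eq:intermediate}
 2F\det G_u\leq(\tr_V\Ric^++2n^2)\det G_u
 +\langle\mathcal W\Omega,\Omega\rangle.
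\end{equation}
Both sides vanish where $\det G_u=0$. Let $\chi$ be a cutoff for
$B_Q\subset B(x_Q,32r_Q)$. We have $|\Omega|\leq C$ and
$|\nabla\Omega|\leq C|\Hess u|$, so one integration by parts gives
\[
 \int\chi\langle\mathcal W\Omega,\Omega\rangle\,dV
 \leq C\int_{B(x_Q,32r_Q)}\bigl(|\Hess u|^2+r_Q^{-1}|\Hess u|\bigr)\,dV.
\]
With \eqref{eq:bochner}--\eqref{eq:intermediate}, this again yields
$E^F(u,Q)\to0$. The first assertion follows.

For \eqref{eq:level} we may assume $e_k^F(Q)<1$. Let $u$ be normalized on
$Q$. The $L^2$ Poincar\'e inequality on $B(x_Q,8r_Q)$, where $|\nabla u|$
is bounded, together with \eqref{eq:gram}, gives
$\int_Q|G_u-I|^2\,dV\leq CE^0(u,Q)\m(Q)$. So the part of $Q$ where
$\det G_u<1/2$ has measure at most $CE^F(u,Q)\m(Q)$. By Chebyshev's
inequality, so does the part where $\det G_u\geq1/2$ and $F>r_Q^{-2}$. Take
the infimum over $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
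Let $Q_0$ be a cube of generation zero, and put
$\varepsilon=\min\{\varepsilon_0,\varepsilon_2\}$. Summing
\eqref{eq:level} over each generation gives
\begin{equation}\label{eq:layer}
 \begin{aligned}
 \int_{Q_0}F^p\,dV
 &\leq\m(Q_0)+\sum_{i\geq0}16^{p(i+1)}\m(Q_0\cap\{F>16^i\})\\
 &\leq\m(Q_0)+C\sum_{Q\in\cD(Q_0)}r_Q^{-2p}\m(Q)e_k^F(Q).
 \end{aligned}
\end{equation}
Let $\mathcal B=\{A\in\cD(Q_0):\sigma_k(A)\geq\varepsilon\}$. It contains
$Q_0$, because $r_{Q_0}=1$. Assign each cube $Q\notin\mathcal B$ to its
last ancestor $A\in\mathcal B$. By Lemma~\ref{lem:curvature}, $Q$ belongs
to $\mathcal A_t(A_1)$ for some child $A_1$ of $A$ and some $t\geq0$.
Lemma~\ref{lem:propagation} and $p'>p$ therefore turn \eqref{eq:layer} into
\begin{equation}\label{eq:B-sum}
 \int_{Q_0}F^p\,dV\leq C\sum_{A\in\mathcal B}r_A^{-2p}\m(A).
\end{equation}

Since $M$ is smooth, $X_Q\to\R^n$ uniformly as $r_Q\to0$ within
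$\cD(Q_0)$. So each point of $Q_0$ lies in a last cube of $\mathcal B$.
That cube has a child with $\sigma_k<\varepsilon$, and by \ref{S:types} it
belongs to $\mathcal B'=\{A\in\mathcal B:\tau(A)\geq\varepsilon\}$. Summing
a geometric series at each point gives
\[
 \sum_{A\in\mathcal B}r_A^{-2p}\mathbf 1_A
 \leq C\sum_{A\in\mathcal B'}r_A^{-2p}\mathbf 1_A.
\]
Bishop's inequality $\m(A)\leq Cr_A^n$ and the identity
$n\alpha-2p=\ell\alpha$ show that $r_A^{-2p}\m(A)\leq C\Gamma(A)$. Hence,
by \eqref{eq:B-sum} and Theorem~\ref{thm:packing},
\[
 \int_{Q_0}F^p\,dV\leq C\,\Gamma(\mathcal B')\leq C\,\m(Q_0)^{1-\alpha}.
\]
The ball $B(x,1)$ meets at most $C$ cubes of generation zero, each of
volume at most $C\Vol B(x,1)$. Since $\alpha=2p/(n-k+1)$, the theorem
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower Ricci bound gives $\mathcal C_{n-1}=\Scal/2\geq-n^2$,
$|\Ric|\leq\Scal_++C(n)$, and $\Vol B(x,1)\leq C(n)$. So \eqref{eq:main}
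follows from Theorem~\ref{thm:family} with $k=n-1$ and
$F=(\mathcal C_{n-1})_+$. If $\Ric\geq0$, applying \eqref{eq:main} to
$R^{-2}g$ gives \eqref{eq:main-scaled}.
\end{proof}

\appendix

\section{Analytic tools on RCD spaces}\label{app:tools}

The following facts hold on $\RCD(-\Lambda,N)$ spaces with
$0\leq\Lambda\leq n-1$ and $2\leq N\leq n$. Here $B$ is a ball of radius
$r$. The constants are uniform for $r\leq1000$, and for all $r$ when
$\Lambda=0$.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T:basic}
The Bishop--Gromov inequality holds and, for some $\kappa=\kappa(n)>1$,
\[
 \fint_B|f-f_B|\leq Cr\fint_B|\nabla f|,\qquad
 \Bigl(\fint_B|f-f_B|^{2\kappa}\Bigr)^{1/\kappa}
 \leq Cr^2\fint_B|\nabla f|^2,
\]
where $f_B$ is the mean. Reverse doubling holds:
$\m(B(x,s))\leq C(s/r)^c\m(B(x,r))$ for $s\leq r\leq\diam X$. Nonnegative
subharmonic functions on $2B$ satisfy the mean value inequality
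$\sup_Bf\leq C\fint_{2B}f$. Nonnegative superharmonic functions on $CB$
satisfy the weak Harnack inequality $(\fint_Bf^c)^{1/c}\leq C\inf_Bf$ for
some $c\in(0,1)$. See \cite{Rajala} and \cite[Chapters~3, 4 and 8]{Bjorn}.

\item\label{T:gradient}
If $\Delta u$ is bounded on $2B$, then \cite{RJiang}
\[
 \sup_B|\nabla u|\leq C\Bigl(r^{-1}\fint_{2B}|u|+r\sup_{2B}|\Delta u|\Bigr).
\]
There is a cutoff $0\leq\chi\leq1$, equal to one on $B$ and supported in
$2B$, with $r|\nabla\chi|+r^2|\Delta\chi|\leq C$ \cite{MondinoNaber}.
Harmonic maps satisfy $|\nabla G_u|\leq C|\nabla u||\Hess u|$ and, weakly,
$\frac12\Delta|\nabla u|^2\geq|\Hess u|^2-\Lambda|\nabla u|^2$
\cite{GigliNDG}.

\item\label{T:kato}
If $\Lambda=0$, $\phi$ is harmonic on an open set, and $q>(N-2)/(N-1)$,
then $|\nabla\phi|^{q/2}\in W^{1,2}_{\rm loc}$ and, weakly,
\[
 \Delta|\nabla\phi|^q\geq c(q,N)\,\bigl|\nabla|\nabla\phi|^{q/2}\bigr|^2,
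 \qquad c(q,N)>0.
\]
This is \cite[Theorem~3.4]{GigliViolo}.

\item\label{T:limit}
Along a convergent sequence of spaces, uniformly bounded harmonic maps on
balls subconverge, locally uniformly, to a harmonic map, and the matrices
$G_u$ converge strongly in $L^1_{\rm loc}$. Conversely, a harmonic map on
the whole limit space is such a limit on every ball \cite{AmbrosioHonda};
see also \cite{BPS}. If an $\RCD(0,N)$ space carries an entire harmonic map
to $\R^j$ with $G_u=I$ and $j\leq N-1$, then it is the product of $\R^j$
and an $\RCD(0,N-j)$ space \cite{GigliSplit,ABS}.
\end{enumerate}

The next lemma collects their standard consequences in the notation of
Section~3. Sequences of cubes may lie in varying spaces.

\begin{lemma}\label{lem:compactness}
Let $1\leq j\leq n-1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\sigma_j(Q_i)\to0$, then $e_j^0(Q_i)\to0$. Along a subsequence
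there are harmonic maps $u_i:B(x_{Q_i},64r_{Q_i})\to\R^j$, normalized on
$Q_i$, with $|\nabla u_i|\leq C$ and $\fint|G_{u_i}-I|\to0$.
\item For every $\varepsilon>0$ there are $t_1\geq1$ and $\eta_1>0$ such
that $e_j^0(Q)<\eta_1$ implies $\sigma_j<\varepsilon$ on $\cD_{t_1}(Q)$.
\item If $\tau(Q_i)\to0$, then $\liminf\sigma_{\ell+1}(Q_i)>0$, and $\tau$
tends to zero on the parents and children of $Q_i$. For children $Q_i'$,
\[
 \m(B(x_{Q_i'},r_{Q_i'}))/\m(B(x_{Q_i},r_{Q_i}))\longrightarrow4^{-\ell}.
\]
\item Let $\ell\geq1$ and let $u:B_Q\to\R^\ell$ be harmonic. If $\tau(Q)$
and $\fint_{B_Q}|G_u-I|$ are sufficiently small, then
\[
 \bigl||u(x)-u(y)|-\sd(x,y)\bigr|\leq r_Q/12\qquad(x,y\in B(x_Q,6r_Q)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), pass to a limit $\R^j\times Y$ of the spaces $X_{Q_i}$, and
approximate its coordinate functions by \ref{T:limit}. Multiplication by
matrices tending to $I$ normalizes the resulting maps. Bochner's inequality
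against a cutoff gives
\[
 E^0(u_i,Q_i)\leq C\fint_{B(x_{Q_i},32r_{Q_i})}|G_{u_i}-I|\,d\m+Cr_{Q_i}^2
 \longrightarrow0.
\]

For (b), suppose that $e_j^0(Q_i)<4^{-4ni}$ and $Q_i'\in\cD_i(Q_i)$. By
\eqref{eq:cubes} and \eqref{eq:gram}, there are harmonic maps $u_i$ with
\[
 \int_{B_{Q_i}}|G_{u_i}-I|\,d\m\leq C4^{-ni}\m(Q_i'),
 \qquad B_{Q_i}\supset B(x_{Q_i'},4^ir_{Q_i'}).
\]
Since $r_{Q_i'}\to0$, every limit of $X_{Q_i'}$ is an $\RCD(0,n)$ space.
By \ref{T:basic}, \ref{T:gradient} and \ref{T:limit}, it carries an entire
harmonic map with $G_u=I$, and so lies in $\mathfrak S_j$. Hence
$\sigma_j(Q_i')\to0$, which proves (b).

Part (c) holds because $\R^\ell\notin\mathfrak S_{\ell+1}$, and because
$\R^\ell$ is unchanged by rescaling and by moving the basepoint. For (d), a
sequence of counterexamples would, after rescaling and subtracting
constants, subconverge locally uniformly to a harmonic map
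$B(0,16)\subset\R^\ell\to\R^\ell$ with $G_u=I$. Such a map is an affine
isometry, which is a contradiction.
\end{proof}

\end{document}
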